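\documentclass[10pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Tr}{Tr}
\def\la{\langle}\def\ra{\rangle}
\def\Z{\mathbb Z}\def\HH{\mathbb H}\def\NN{\mathcal N}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Condensation of the hard-core Bose--Hubbard gas at every density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider hard-core bosons on $\Z^d$, $d\ge2$, in the thermodynamic limit. We prove that the ground state exhibits Bose--Einstein condensation at every density $0<\rho<1$, with condensate density
$$\rho_0\ge c_d\,\rho(1-\rho).$$
Equivalently, the spin-$\frac12$ XY model has long-range order at every magnetization below saturation. This removes the restriction to half filling from the theorem of Kennedy, Lieb and Shastry. For $d\ge3$ the condensate survives up to temperatures of order $(\rho(1-\rho))^{2/d}$. We also prove ground state condensation for the Bose--Hubbard gas at every non-integer filling when the repulsion is finite and sufficiently strong. The proofs use an infrared bound obtained from two copies of the system, without reflection positivity.
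\end{abstract}
\maketitle

\section{Introduction}

The theory of the interacting Bose gas rests on the hypothesis that one orbital is macroscopically occupied. Its predictions for the energy at low density have been confirmed, both in the continuum \cite{LSSY,FS,BBCOS} and, to leading order, for the Bose--Hubbard gas by Mokrza\'nski, Napi\'orkowski and Wojtkiewicz \cite{MNW}. Energy asymptotics do not settle the hypothesis itself, since the spectral gap closes in the thermodynamic limit. For the continuum hard-sphere gas at sufficiently small density, condensation was proved in recent preprints \cite{OAI1,OAI2}.

On a lattice, diluteness is believed to be unnecessary. In the phase diagram of Fisher, Weichman, Grinstein and Fisher \cite{FWGF}, the ground state in dimension $d\ge2$ is condensed at every non-integer filling, however strong the repulsion. The insulating phase at integer filling and strong repulsion is established \cite{FFU}. The condensed phase is harder, because it breaks a continuous symmetry in a regime with no small parameter. The basic case is the hard-core gas, introduced by Matsubara and Matsuda \cite{MM} as a model of liquid helium. It is equivalent to the spin-$\frac12$ XY model in a transverse field.

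Dyson, Lieb and Simon \cite{DLS} proved condensation for this gas at low temperature in $d\ge3$, using the infrared bounds of \cite{FSS}. Kennedy, Lieb and Shastry \cite{KLS} proved it for the ground state in $d\ge2$; see also \cite{KK,ALSSY} and the survey \cite{BU}. All these results require density exactly $\frac12$, since their proofs use reflection positivity, which is not available at other densities \cite[Chapter 11]{LSSY}. A different, path integral approach has been proposed in the preprint \cite{Suto}; we make no use of it.

Here we prove that the hard-core gas condenses at all densities, in the ground state for $d\ge2$ and at low temperature for $d\ge3$. We then extend the ground state result to every non-integer filling at large finite repulsion.

The idea is as follows. Two independent copies of the gas can be described by their sum and difference fields. After the difference field is multiplied by $i$, the doubled Hamiltonian has non-positive off-diagonal entries, whatever the density. Twisting the two fields in opposite directions therefore cannot lower the energy. The current coupled to this twist moves a particle from one copy to the other, so its correlations factorize into one-body correlations of the original gas. The result is a nonlinear bound on the momentum distribution, which leaves too little room outside the condensate.

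Duplicate variables go back to Ginibre \cite{Gin}. They were used for correlation inequalities in the spin-$\frac12$ XY model by Gallavotti \cite{Gal}, Suzuki \cite{Suz}, and Benassi, Lees and Ueltschi \cite{BLU}. The passage from a response bound to equal-time correlations follows \cite{FB,DLS}, and testing an infrared bound against the energy sum rule is the idea of \cite{KLS}. Our contribution is the infrared bound of Proposition~\ref{prop:IR} and the proof that it suffices at all densities.

Section~\ref{sec:model} contains the statements, and Section~\ref{sec:IR} the proof of the infrared bound. We deduce condensation for $d\ge3$ in Section~\ref{sec:d3} and for $d=2$ in Section~\ref{sec:d2}. Finite repulsion is treated in Section~\ref{sec:U}. The appendices contain the explicit integrals and numerical inequalities.

\section{The model and the main results}\label{sec:model}

Let $d\ge2$, $L\ge4$, $\Lambda=(\Z/L\Z)^d$ and $V=L^d$. We write $x\sim y$ for nearest neighbors. The Bose--Hubbard Hamiltonian is
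\begin{equation}
H=-\sum_{x\in\Lambda}\sum_{y\sim x}a_x^*a_y+\frac U2\sum_{x\in\Lambda}n_x(n_x-1),\qquad n_x=a_x^*a_x .
\end{equation}
Up to a multiple of $\NN=\sum_xn_x$, this is the model of \cite{MNW} on the cubic lattice. In the hard-core case $U=\infty$, each site carries $\mathbb C^2$, $a_x=|0\ra\la1|_x$, and the second sum is absent.

By the Perron--Frobenius theorem, $H$ has a unique $N$-particle ground state $\psi_N$, with energy $E_N$. It is positive in the occupation basis and invariant under the symmetries of the torus. For $k\in(\frac{2\pi}L\Z/2\pi\Z)^d$ put
$$\hat a_k=V^{-1/2}\sum_xe^{-ik\cdot x}a_x,\qquad g_k=\la\hat a_k^*\hat a_k\ra .$$
The condensate density is $g_0/V=V^{-2}\sum_{x,y}\la a_x^*a_y\ra$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $U=\infty$ and $d\ge2$. There is $c_d>0$ such that, for every $\rho\in(0,1)$, the ground states satisfy
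$$\liminf_{L\to\infty,\ N/V\to\rho}\ \frac{g_0}V\ge c_d\,\rho(1-\rho).$$
\end{theorem}

\begin{theorem}\label{thm:T}
Let $U=\infty$ and $d\ge3$. There are $c_d,c_d',L_d>0$ with the following property. Let $L\ge L_d$, and let $\rho$ be the density of the Gibbs state of $H-\mu\NN$ at temperature $T$. Then, in this state,
$$T\le c_d'\big(\rho(1-\rho)\big)^{2/d}\quad\Longrightarrow\quad \frac{g_0}V\ge c_d\,\rho(1-\rho).$$
In particular, for every $|\mu|<2d$ and all sufficiently small $T>0$ we have $\liminf_{L\to\infty}g_0/V>0$.
\end{theorem}

\begin{theorem}\label{thm:U}
Let $d\ge2$ and let $\mathcal K\subset(0,\infty)\setminus\Z$ be compact. There are $c,U_0,L_0>0$ such that the ground state satisfies $g_0/V\ge c$ whenever $U_0\le U<\infty$, $L\ge L_0$ and $N/V\in\mathcal K$.
\end{theorem}

The range $|\mu|<2d$ is the whole interval between the empty and the filled lattice, and $\rho^{2/d}$ is the order of the critical temperature of the ideal gas. We have not optimized the constants. Theorem~\ref{thm:U} does not cover intermediate $U$, and our threshold $U_0$ is not uniform as the filling approaches an integer.

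We now state the estimate behind these theorems. Let $U=\infty$, and let $\la\cdot\ra$ be a ground state or a Gibbs state of density $\rho$. By the symmetry $a_x\leftrightarrow a_x^*$ we may assume $\rho\le\frac12$. With $\sigma_x=[a_x,a_x^*]=1-2n_x$ and $x\sim y$, put
\begin{gather*}
s=1-2\rho,\qquad w=\rho(1-\rho),\qquad W=\la a_x^*a_y\ra,\qquad Q=\la\sigma_x\sigma_y\ra,\qquad r=\sqrt{2d(w+W^2)},\\
\gamma_k=\frac1d\sum_{j=1}^d\cos k_j,\qquad v_k=\Big(\frac1d\sum_{j=1}^d\sin^2k_j\Big)^{1/2}.
\end{gather*}
We write $\av f=V^{-1}\sum_kf_k$, and $\av'f$ for the same sum restricted to $v_k\ne0$. Since $\la a_x^*a_y\ra\ge0$ for all $x,y$, we have
\begin{equation}\label{sumrules}
0\le g_k\le g_0,\qquad \la\hat a_k\hat a_k^*\ra=g_k+s,\qquad \av(\gamma g)=W\le\rho=\av g .
\end{equation}
Finally, let
\begin{equation}\label{defD}
h_k=\la\hat a_k^*[H,\hat a_k]\ra,\qquad D_k=2d(2W-Q\gamma_k)g_k+sh_k .
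\end{equation}

\begin{prop}\label{prop:IR}
We have $D_k\ge0$ and $\av D\le4Wr^2$. Moreover:
\begin{enumerate}
\item[a)] In the ground state, for every function $\varphi\ge0$,
\begin{equation}\label{IR}
\av\big(\varphi\, v\,g(g+s)\big)\le\tfrac12\sqrt{W\av(\varphi^2D)} .
\end{equation}
In particular $\av\big(v\,g(g+s)\big)\le Wr$.
\item[b)] In the Gibbs state, $g\le f+f'$ for some functions $f,f'\ge0$ with
$$\av\big(vf(f+s)\big)\le Wr,\qquad \av\big(v^2f'(f'+s)\big)\le\tfrac12TW .$$
\end{enumerate}
\end{prop}

Below, $\int$ without limits is the normalized integral over $[-\pi,\pi]^d$, and $t_+=\max(t,0)$. The letter $C$ stands for constants independent of the volume.

\section{The infrared bound}\label{sec:IR}

\subsection{Two copies of the gas}

In this subsection and the next we allow $0<U\le\infty$. Let $\HH=H\otimes1+1\otimes H$, and denote the annihilation operators of the two copies by $a_{1,x}$ and $a_{2,x}$. Put
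$$b_x=\frac{a_{1,x}+a_{2,x}}{\sqrt2},\qquad c_x=i\,\frac{a_{1,x}-a_{2,x}}{\sqrt2}.$$
Then
\begin{equation}\label{bc}
b_x^*b_y+c_x^*c_y=a_{1,x}^*a_{1,y}+a_{2,x}^*a_{2,y},\qquad
b_x^*b_y-c_x^*c_y=a_{1,x}^*a_{2,y}+a_{2,x}^*a_{1,y}.
\end{equation}
For $U<\infty$, $b$ and $c$ are independent Bose fields, and we use their occupation basis. For $U=\infty$ we use at each site the orthonormal basis
$$|0\ra,\qquad|b\ra=b^*|0\ra,\qquad|c\ra=c^*|0\ra,\qquad|2\ra=a_1^*a_2^*|0\ra,$$
in which
$$b^*=|b\ra\la0|+|2\ra\la b|,\qquad c^*=|c\ra\la0|+|2\ra\la c| .$$
Coordinates and matrix entries in the doubled space always refer to these product bases.

\begin{lemma}\label{lem:pos}
The off-diagonal entries of $\HH$ are non-positive. On the subspace with $2N$ particles in total we have $\HH\ge2E_N$. In particular $N\mapsto E_N$ is convex. The vector $\Psi=\psi_N\otimes\psi_N$ has non-negative coordinates.
\end{lemma}

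\begin{proof}
The operators $b_x,c_x$ have non-negative entries, so the hopping term has the required sign by \eqref{bc}. For $U<\infty$ the same holds for the interaction, because at each site
$$a_1^{*2}a_1^2+a_2^{*2}a_2^2=\tfrac12(b^{*2}b^2+c^{*2}c^2)+2b^*b\,c^*c-\tfrac12(b^{*2}c^2+c^{*2}b^2).$$
Exchanging the copies sends $b\to b$ and $c\to-c$. Hence the exchange-symmetric subspace $\mathcal S$ with $2N$ particles is spanned by the basis vectors with an even number of $c$-particles (for $U=\infty$, of sites in the state $|c\ra$). The vector
$$\Omega=\Big(\sum_xa_{1,x}^*\Big)^N\Big(\sum_xa_{2,x}^*\Big)^N|0\ra
=2^{-N}\Big[\Big(\sum_xb_x^*\Big)^2+\Big(\sum_xc_x^*\Big)^2\Big]^N|0\ra$$
has a strictly positive coordinate on each of them.

The restriction of $\HH$ to $\mathcal S$ has a ground state with non-negative coordinates. This state overlaps with $\Omega$, so it has a non-zero component with $N$ particles in each copy. Its energy is therefore at least $2E_N$. Since $\psi_M\otimes\psi_{2N-M}+\psi_{2N-M}\otimes\psi_M\in\mathcal S$, we get $E_M+E_{2N-M}\ge2E_N$ for all $M$, which is the second claim. Finally, $e^{-t(\HH-2E_N)}\Omega$ has non-negative coordinates and converges to a positive multiple of $\Psi$ as $t\to\infty$.
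\end{proof}

By convexity, $E_N$ is a lower bound for the energy of every state with \emph{mean} particle number $N$. For $U=\infty$ we have $E_N=-2dVW$, and the trial state $\bigotimes_x(\sqrt{1-\rho}\,|0\ra+\sqrt\rho\,|1\ra)$ gives, in the ground state,
\begin{equation}\label{Ww}
W\ge w .
\end{equation}

\begin{lemma}\label{lem:corr}
Let $U=\infty$, and let $y\ne y'$ be neighbors of $x$. In the ground state and in the Gibbs state,
\begin{gather}
\la n_xn_y\ra\ge\rho^2-W^2,\quad\text{that is,}\quad Q\ge s^2-4W^2,\label{corr1}\\
(1-\rho)\la a_y^*n_xa_{y'}\ra+\rho\la a_y^*(1-n_x)a_{y'}\ra\ge W^2.\label{corr2}
\end{gather}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:pos}, an operator with non-negative entries has non-negative expectation in the doubled state. At each site let
$$Y=i(a_2^*a_1-a_1^*a_2)=|c\ra\la b|+|b\ra\la c|,\qquad Z=n_1-n_2=i|c\ra\la b|-i|b\ra\la c| .$$
The entries of $Y_xY_y+Z_xZ_y$ are $0$ or $2$, and its expectation is $2W^2+2(\la n_xn_y\ra-\rho^2)$. This proves \eqref{corr1}.

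The projections $\pi^b=|b\ra\la b|$ and $\pi^c=|c\ra\la c|$ satisfy
$$\pi^b+\pi^c=n_1(1-n_2)+n_2(1-n_1),\qquad\pi^b-\pi^c=a_1^*a_2+a_2^*a_1 .$$
Together with \eqref{bc}, this shows that the expectation of $b_y^*b_{y'}\pi^c_x+c_y^*c_{y'}\pi^b_x$ is the left side of \eqref{corr2} minus $W^2$.
\end{proof}

\subsection{Response to a twist}

Put
$$R_k=\hat a_{1,k}^*\hat a_{2,k}+\hat a_{2,k}^*\hat a_{1,k},\qquad J_j=2\sum_k\sin k_j\,R_k .$$
In the doubled Gibbs state we use the Duhamel product $(A,B)=\int_0^{1/T}\la e^{t\HH}Ae^{-t\HH}B\ra\,dt$ of operators which conserve the total particle number.

\begin{lemma}\label{lem:twist}
In the ground state, for every vector $\Phi$ with $2N$ particles,
\begin{equation}\label{twist}
|\la\Phi,J_j\Psi\ra|^2\le2VW\,\la\Phi,(\HH-2E_N)\Phi\ra .
\end{equation}
In the Gibbs state of the hard-core gas, $(J_j,J_j)\le4VW$.
\end{lemma}

\begin{proof}
In $\HH$, multiply each term $b_x^*b_{x+e_j}$ by $e^{i\theta}$, each term $c_x^*c_{x+e_j}$ by $e^{-i\theta}$, and their adjoints by the conjugate phases. By \eqref{bc} the result is
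$$\HH(\theta)=\HH+(1-\cos\theta)K_j+\sin\theta\,J_j,\qquad K_j=\sum_x(b_x^*b_{x+e_j}+c_x^*c_{x+e_j}+\text{h.c.}).$$
Here $\la K_j\ra=4VW$ and $\la J_j\ra=0$. The diagonal entries are unchanged, and the off-diagonal entries have not increased in modulus. Replacing the coordinates of a vector by their absolute values and using Lemma~\ref{lem:pos}, we find $\HH(\theta)\ge2E_N$ on the $2N$-particle space.

Evaluate this inequality on $\Psi-\theta\Phi$. The terms of order $0$ and $1$ in $\theta$ vanish, and the term of order $2$ gives
$$\la\Phi,(\HH-2E_N)\Phi\ra-2\operatorname{Re}\la\Phi,J_j\Psi\ra+2VW\ge0 .$$
Optimizing over multiples of $\Phi$ proves \eqref{twist}.

For the Gibbs state, let $\NN_2$ be the total particle number, which is diagonal. For large $C$, the matrix $C-\HH+\mu\NN_2$ dominates $C-\HH(\theta)+\mu\NN_2$ entrywise in modulus. Expanding the exponential shows that $\Tr e^{-(\HH(\theta)-\mu\NN_2)/T}$ is maximal at $\theta=0$. Its second derivative there is a positive multiple of $(J_j,J_j)-\la K_j\ra$.
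\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{prop:IR}]
\textit{Step 1.} The copies are independent, and each conserves its own particle number and momentum. Hence
\begin{equation}\label{RR}
\la R_kR_p\ra=2\delta_{k,p}\,g_k(g_k+s),\qquad
\la R_k[\HH,R_p]\ra=2\delta_{k,p}\big(g_k\la\hat a_k[H,\hat a_k^*]\ra+(g_k+s)h_k\big).
\end{equation}
Let $B_x=\sum_{y\sim x}a_y$, so that $[H,a_x]=\sigma_xB_x$. Using $\la[H,\hat a_k^*\hat a_k]\ra=0$ and $[a_x,\sigma_x]=-2a_x$, we obtain
\begin{equation}\label{dc}
\la\hat a_k[H,\hat a_k^*]\ra+h_k=\la[\hat a_k,[H,\hat a_k^*]]\ra=2d(2W-Q\gamma_k).
\end{equation}
Thus $\la R_k[\HH,R_k]\ra=2D_k$. This is non-negative, by Lemma~\ref{lem:pos} in the ground state and by Step 3 in the Gibbs state. Moreover $\av h=\la a_x^*\sigma_xB_x\ra=2dW$. By \eqref{sumrules} and \eqref{corr1},
$$\av D=2dW(2\rho-Q+s)=2dW(1-Q)\le4Wr^2 .$$

\textit{Step 2.} In the ground state, apply \eqref{twist} to $\Phi=\sum_k\varphi^{(j)}_kR_k\Psi$, where $\varphi^{(j)}_k=\varphi_k\sin k_j/v_k$ for $v_k\ne0$ and $\varphi^{(j)}_k=0$ otherwise. By \eqref{RR},
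$$\av\big(\varphi^{(j)}\sin k_j\;g(g+s)\big)\le\tfrac12\sqrt{W\av\big((\varphi^{(j)})^2D\big)} .$$
Averaging over $j$ and using the concavity of the square root gives \eqref{IR}.

\textit{Step 3.} In the Gibbs state put $\chi_k=(R_k,R_k)$. Since $(R_k,R_p)=0$ for $k\ne p$, Lemma~\ref{lem:twist} gives $\av(v^2\chi)\le W$. Expansion in eigenvectors of $\HH$ yields a positive measure $\nu_k$ on the energy differences $\omega$ such that
$$\chi_k=\int_{\mathbb R}d\nu_k,\qquad 4D_k=\int_{\mathbb R}\omega^2d\nu_k,\qquad\la R_k^2\ra=\int_{\mathbb R}\frac\omega2\coth\frac{\omega}{2T}\,d\nu_k .$$
The last integrand is at most $|\omega|/2+T$. By the Cauchy--Schwarz inequality,
$$g(g+s)\le\tfrac12\sqrt{\chi D}+\tfrac12T\chi .$$
Define $f,f'\ge0$ by $f(f+s)=\frac12\sqrt{\chi D}$ and $f'(f'+s)=\frac12T\chi$. As $t\mapsto t(t+s)$ is increasing and superadditive on $[0,\infty)$, we have $g\le f+f'$. The bounds in b) follow from $\av(v^2\chi)\le W$, Step 1 and the Cauchy--Schwarz inequality.
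\end{proof}

\section{The lower bound in three and more dimensions}\label{sec:d3}

\subsection{The ground state}

For $f\ge0$ and $\tau,v>0$, maximizing a quadratic function gives
\begin{equation}\label{young}
\gamma_+f\le\tau vf(f+s)+\frac{(\gamma-\tau sv)_+^2}{4\tau v}.
\end{equation}
We show in Appendix~\ref{app:int} that, for all $d\ge3$,
\begin{equation}\label{I01}
I_0:=\int\frac{\gamma_+^2}v\le\frac{0.39}{\sqrt{2d}},\qquad I_1:=\int\frac{\gamma_+^3}{v^2}\le\frac{1.56}{2d}.
\end{equation}

\begin{lemma}\label{lem:d3}
Let $d\ge3$, and let $L$ be large, depending only on $d$. If $W\ge0.99w$ and $f\ge0$ satisfies $\av(vf(f+s))\le Wr$, then $\av'(\gamma_+f)\le0.996\,W$.
\end{lemma}

\begin{proof}
Suppose first that $s\le\frac12$. Then $w\ge\frac3{16}$, so $(r/W)^2\le2d\cdot6.442$ and $rI_0\le0.99W$. Taking $\tau=1/(2r)$ in \eqref{young},
$$\av'(\gamma_+f)\le\frac W2+\frac r2\av'\frac{\gamma_+^2}{v}\le(0.995+o(1))W .$$
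Suppose now that $s\ge\frac12$. Then $w\le\frac3{16}$. By convexity in $W\in[0.99w,1]$ we have $r^2/W=2d(w/W+W)\le2d\cdot1.2$. Use $(\gamma-t)_+^2\le4\gamma_+^3/(27t)$ and $\tau=2/(3r)$ in \eqref{young} to get
$$\av'(\gamma_+f)\le\frac{2W}3+\frac{r^2}{12s}\av'\frac{\gamma_+^3}{v^2}\le(0.98+o(1))W .$$
In both cases $o(1)$ comes from the Riemann sums for \eqref{I01} and depends only on $d$ and $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $d\ge3$]
At most $2^d$ momenta have $v_k=0$. By \eqref{sumrules},
\begin{equation}\label{final}
W\le2^dg_0/V+\av'(\gamma_+g).
\end{equation}
By \eqref{Ww} and Proposition~\ref{prop:IR}, Lemma~\ref{lem:d3} applies to $f=g$. Hence $2^dg_0/V\ge0.004\,w$.
\end{proof}

\subsection{Positive temperature}

\begin{proof}[Proof of Theorem \ref{thm:T}]
Put $\delta=T\rho^{-2/d}\le c_d'$. By subadditivity, the entropy per site is at most $S(\rho)=-\rho\ln\rho-(1-\rho)\ln(1-\rho)$. The Gibbs variational principle, with the trial state used for \eqref{Ww}, gives $2dW\ge2dw-TS(\rho)$. Since $\rho^{2/d}S(\rho)\le Cw$, we have $W\ge0.99w$ if $c_d'$ is small. Thus Lemma~\ref{lem:d3} applies to the function $f$ of Proposition~\ref{prop:IR} b).

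To estimate $f'$, let $\eta=(4\rho)^{1/d}$. The set $\{v>\eta\}$ is empty unless $s\ge\frac12$, and $\av'(v^{-2}1_{v\le\eta})\le C\eta^{d-2}$ for all $L$. Using the Cauchy--Schwarz inequality on $\{v\le\eta\}$, and $W\le\rho$,
$$\av'f'\le C\sqrt{T\rho\,\eta^{d-2}}+T\rho\,\eta^{-2}\le C\rho(\sqrt\delta+\delta).$$
For small $c_d'$ this is at most $0.001W$, and \eqref{final} gives $2^dg_0/V\ge0.003W$.

For the last statement, we use product trial states of all densities. Since $W\le\rho$, they give
$$(2d+\mu)\rho+T\ln2\ge(2d+\mu)^2/(8d).$$
Thus for $\mu>-2d$ the density is bounded away from $0$, uniformly in $L$ and in small $T$. By symmetry it is bounded away from $1$ for $\mu<2d$.
\end{proof}

\section{The lower bound on the square lattice}\label{sec:d2}

Now let $d=2$ and consider the ground state. Near half filling the choice $\varphi=1$ and the energy sum rule are not sufficient. We will add information on second neighbors, obtained from one site and its four neighbors, in the spirit of Anderson's energy bound \cite{And}.

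\subsection{Local estimates}

Put
$$X_0=\tfrac1{16}\la B_x^*(1-n_x)B_x\ra,\qquad X_1=\tfrac1{16}\la B_x^*n_xB_x\ra,\qquad W_s=0.2689-0.2865\,s^2,$$
and
\begin{equation}\label{xi}
\xi_1=\frac{W^2}{1-\rho}-\frac{W^2}2-\frac{\rho s}4,\qquad\xi_2=\frac{\rho^2-W^2}2 .
\end{equation}

\begin{lemma}\label{lem:local}
The following hold.
\begin{enumerate}
\item[a)] $W\ge\max(w,W_s)$.
\item[b)] $sh_k\ge0$, $\ \av((1+\gamma)h)=4(W+X_0-X_1)$, and $\av(\gamma^2g)=X_0+X_1\le\frac38$.
\item[c)] $X_0\ge W^2/\rho$, $\ X_1\ge\xi_1$, and $\rho X_0+(1-\rho)X_1\ge W^2+(1-\rho)\xi_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) By \eqref{Ww} we may assume $W_s>w$, so $s<\frac34$. Let $\sigma^1=a+a^*$, $\sigma^2$, $\sigma^3=\sigma$ be the Pauli matrices. Each bond contributes $-\frac12(\sigma_x^1\sigma_y^1+\sigma_x^2\sigma_y^2)$ to $H$. Put
$$S=\sin\vartheta\,\sigma^1+\cos\vartheta\,\sigma^3,\qquad A^\pm=2^{-1/2}\big(\sigma^2\pm(\cos\vartheta\,\sigma^1-\sin\vartheta\,\sigma^3)\big).$$
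Apply the commuting unitaries $\exp(\pm\frac i2\phi A_x^+A_y^+)$, one for each bond, to the product state with $S_x=1$. Adjacent sites have no common neighbor. Therefore, for one of the two choices of the overall sign and for $x\sim y$,
$$\la S_x\ra=\cos^4\phi,\quad\la S_xS_y\ra=\cos^6\phi,\quad\la A_x^\pm A_y^\pm\ra=0,\quad\la A_x^\pm A_y^\mp\ra=\sin\phi\cos^3\phi .$$
Expectations containing an odd number of factors $A^\pm$ vanish. It follows that
$$\la\sigma_x^3\ra=\cos\vartheta\cos^4\phi,\qquad\la\sigma_x^1\sigma_y^1+\sigma_x^2\sigma_y^2\ra=\sin^2\vartheta\,(\cos^6\phi+\sin\phi\cos^3\phi).$$
Take $\sin\phi=\frac18$ and choose $\vartheta$ so that $\la\sigma_x^3\ra=s$. By convexity of $E_N$,
$$W\ge\tfrac14\big(1-s^2\cos^{-8}\phi\big)(\cos^6\phi+\sin\phi\cos^3\phi)\ge0.26898-0.28648\,s^2 .$$

b) The symmetry $a_x\leftrightarrow a_x^*$ preserves the energy and increases the particle number by $sV$. Convexity then gives $s(E_{N-1}-E_N)\ge0$, while $h_k\ge(E_{N-1}-E_N)g_k$. The identities follow from $\av h=4W$ and $\av(\gamma h)=\frac14\la B_x^*\sigma_xB_x\ra$. Finally $B_x^*B_x\le6$, since $B_x$ is a ladder operator for four spins $\frac12$.

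c) We have $4W=\la a_x^*(1-n_x)B_x\ra=\la a_xn_xB_x^*\ra$. With $P=\la n_xn_y\ra$ for $y\sim x$, the Cauchy--Schwarz inequality gives $W^2\le\rho X_0$ and
$$16W^2\le(1-\rho)\la n_xB_xB_x^*\ra=(1-\rho)\big(16X_1+4(\rho-2P)\big).$$
Next, sum \eqref{corr2} over the twelve ordered pairs $y\ne y'$ and add the terms with $y=y'$. This gives
$$16\big(\rho X_0+(1-\rho)X_1\big)\ge12W^2+4\rho^2+4sP .$$
It remains to insert $P\ge\rho^2-W^2$ in both displays.
\end{proof}

For the rest of the section we pass to a subsequence along which all bounded quantities converge, and denote the limits by the same letters. Let $\rho_0=\lim g_0/V$. We will show that $\rho_0\ge10^{-3}w$. Note that $k=0$ is now the only momentum with $v_k=0$ and $\gamma_k>0$.

\subsection{Densities up to one quarter}

Let $s\ge\frac12$. Appendix~\ref{app:int} shows that
\begin{equation}\label{It}
\int\frac{(\gamma-tv)_+^2}v\le I(t):=\frac1\pi\int_0^{1/t}\frac{(1-t\eta)^2}{(1+\eta^2)^{3/2}}\,d\eta=\frac{\sqrt{1+t^2}-2t+t^2\operatorname{arsinh}(1/t)}\pi .
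\end{equation}
Use \eqref{young} with $f=g$ and $\tau=3/(5r)$, together with Proposition~\ref{prop:IR} and $W=\av(\gamma g)$. We obtain
\begin{equation}\label{Theta}
\rho_0\ge W\Big(\frac25-\frac5{12}\Theta\Big),\qquad\Theta=\frac rW\,I\Big(\frac{3s}{5r}\Big).
\end{equation}
By Lemma~\ref{lem:numB}, $\Theta\le0.957$. Hence $\rho_0\ge10^{-3}w$.

\subsection{Densities from one quarter to one half}

Let $s\le\frac12$, and put $G_1=\av(\gamma_+g)$ and $G_2=\av(\gamma_+^2g)$. Since $\gamma+\gamma^2\le0$ for $\gamma\le0$,
\begin{equation}\label{G}
G_1\ge W,\qquad G_1+G_2\ge W+X_0+X_1 .
\end{equation}
We use \eqref{IR} with $\varphi=\sqrt{\gamma_+}$.

\textit{Step 1.} Put $\alpha_1=2W+\frac s2$ and $\alpha_2=4W^2+\frac s2-s^2$. In \eqref{defD} we bound $Q$ by \eqref{corr1}, and we use $s\gamma_+h\le\frac s2(1+\gamma)h$. By Lemma~\ref{lem:local} b) and \eqref{G},
$$\tfrac14\av(\gamma_+D)\le\alpha_1G_1+\alpha_2G_2-sX_1 .$$
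Since $\sqrt{Wt}\le0.55\,t+0.4546\,W$ for $t\ge0$, the right side of \eqref{IR} is at most
$$0.55\,(\alpha_1G_1+\alpha_2G_2-sX_1)+0.4546\,W .$$

\textit{Step 2.} Let $p=0.52+0.38\,\gamma$. For $\gamma,v>0$, expanding $(g+\frac s2-p\sqrt\gamma/v)^2\ge0$ gives
$$\sqrt\gamma\,v\,g(g+s)\ge2\gamma pg+s\gamma p-\frac{\gamma^{3/2}p^2}v-\frac{s^2}4\sqrt\gamma\,v .$$
By Appendix~\ref{app:int},
\begin{equation}\label{three}
\int\gamma_+p\ge0.1528,\qquad\int\frac{\gamma_+^{3/2}p^2}v\le0.2212,\qquad\int\sqrt{\gamma_+}\,v\le0.202 .
\end{equation}
We sum over the momenta $k\ne0$ with $\gamma_k>0$. The left side of \eqref{IR} is thus at least
$$1.04\,G_1+0.76\,G_2-1.8\,\rho_0+\zeta,\qquad\zeta=0.1528\,s-0.0505\,s^2-0.2212 .$$

\textit{Step 3.} With $\ell'=1.04-0.55\,\alpha_1$ and $\ell=0.76-0.55\,\alpha_2$, the two steps give
$$1.8\,\rho_0\ge\ell'G_1+\ell G_2+0.55\,sX_1-0.4546\,W+\zeta .$$
Lemma~\ref{lem:local} implies $\frac38\ge W^2/\rho+\xi_1\ge\frac72W^2-\frac1{32}$. Hence
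\begin{equation}\label{ell}
W^2\le0.1161,\qquad\ell\ge0.47 .
\end{equation}
Also $\ell'\ge\ell$, because $\alpha_1-\alpha_2=2W-4W^2+s^2\le\frac12$. By \eqref{G},
$$\ell'G_1+\ell G_2\ge\ell'W+\ell(X_0+X_1).$$
Next, Lemma~\ref{lem:local} c) gives
$$\ell X_0+(\ell+0.55s)X_1\ge\ell W^2/\rho+(\ell+0.55s)\xi_i,\qquad i=1,2 .$$
This is immediate for $i=1$. For $i=2$, write the left side as
$$\frac{\ell+0.55s}{1-\rho}\big(\rho X_0+(1-\rho)X_1\big)+\frac{s(\ell-0.55\rho)}{1-\rho}X_0 .$$
Setting $\Gamma_i=W^2/\rho+\xi_i$, we arrive at
\begin{equation}\label{F}
1.8\,\rho_0\ge F_i(s,W):=(0.5854-0.55\,\alpha_1)W+\zeta+\ell\,\Gamma_i+0.55\,s\,\xi_i,\qquad i=1,2 .
\end{equation}
These are explicit functions of $s$ and $W$. By Lemma~\ref{lem:numA}, one of them is at least $0.0019$. Thus $\rho_0\ge10^{-3}$, and Theorem~\ref{thm:main} is proved.\qed

\section{Finite repulsion}\label{sec:U}

Long-range order is not continuous under local limits, so Theorem~\ref{thm:U} does not follow from Theorem~\ref{thm:main}. Instead we use that Lemmas~\ref{lem:pos} and~\ref{lem:twist} hold exactly for finite $U$.

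\begin{proof}[Proof of Theorem \ref{thm:U}]
By compactness, it suffices to prove $\liminf g_0/V>0$ along every sequence with $U\to\infty$, $L\to\infty$ and $N/V\to m+\varrho$, where $m\ge0$ is an integer and $0<\varrho<1$. We may pass to subsequences. All $o(1)$ terms refer to this sequence.

\textit{Step 1.} Subtracting an affine function of $\NN$, we replace the interaction in $H$ by $\frac U2\sum_x(n_x-m)(n_x-m-1)$. This changes neither the ground state, nor the convexity of $E_N$, nor \eqref{twist}. Let $\Pi_x$ project onto $n_x\in\{m,m+1\}$, and put $\alpha_x=|m\ra\la m+1|_x$ and $\kappa=\sqrt{m+1}$. Then $\alpha_x$ commutes with the interaction and with $\Pi_x$, and $\Pi_xa_x\Pi_x=\kappa\alpha_x$.

Now $E_N\le0$, and the hopping term is bounded by $2dN$. Therefore $\la(1+n_x)^2(1-\Pi_x)\ra\le C/U$. Suppose that $O$ is a fixed operator on finitely many sites which is bounded relative to their total particle number. If $\Pi$ is the product of the $\Pi_x$ over these sites, it follows that
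\begin{equation}\label{proj}
\la O\ra=\la\Pi O\Pi\ra+o(1).
\end{equation}

We may assume that $\la[\alpha_x,\alpha_x^*]\ra$ has a fixed sign. Put $\tilde a_x=\alpha_x$ if it is non-negative, and $\tilde a_x=\alpha_x^*$ otherwise. A tilde will denote quantities formed from $\tilde a_x$, with $\tilde n_x=\tilde a_x^*\tilde a_x$, $\tilde\sigma_x=[\tilde a_x,\tilde a_x^*]$ and $\tilde s=\la\tilde\sigma_x\ra\ge0$. Then $\tilde\rho\to\min(\varrho,1-\varrho)>0$ and $\tilde s=1-2\tilde\rho+o(1)$. Positivity of $\psi_N$ gives
\begin{equation}\label{gg}
\tilde g_k\le\tilde g_0\le\la\hat\alpha_0^*\hat\alpha_0\ra\le g_0 .
\end{equation}

\textit{Step 2.} We check that \eqref{sumrules}, \eqref{Ww} and Lemmas~\ref{lem:corr} and~\ref{lem:local} hold for the new quantities up to $o(1)$, with $h$ replaced by $\kappa^{-2}\tilde h$. For the identities and the Cauchy--Schwarz bounds this is \eqref{proj}. Three points remain.

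First, $E_N\ge-2dVW$ and $W=\kappa^2\tilde W+o(1)$. Using hard-core trial states in the range of $\prod_x\Pi_x$, we get the lower bounds on $\tilde W$.

Second, consider in the doubled one-site space the four vectors
$$|m,m\ra,\quad\frac{|m+1,m\ra+|m,m+1\ra}{\sqrt2},\quad\frac{|m+1,m\ra-|m,m+1\ra}{i\sqrt2},\quad|m+1,m+1\ra .$$
With $M=b^{*2}+c^{*2}$, they are positive multiples of $M^m|0\ra$, $b^*M^m|0\ra$, $c^*M^m|0\ra$ and $M^{m+1}|0\ra$. Hence they have non-negative coordinates, and the proof of Lemma~\ref{lem:corr} applies to $\alpha_x$. Both of its inequalities are invariant under $\alpha\leftrightarrow\alpha^*$, up to $o(1)$.

Third, apply at each site the unitary which exchanges $|m\ra$ and $|m+1\ra$ and fixes the other occupation states. By \eqref{proj} this changes the energy by $o(V)$. It changes the mean particle number by $\pm\tilde sV$, with the upper sign if $\tilde a=\alpha$. Convexity gives $\tilde s(E_{N\mp1}-E_N)\ge-o(1)$. Thus $\tilde s\tilde h_k\ge-o(1)\tilde g_k$, uniformly in $k$.

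\textit{Step 3.} In \eqref{twist} we use test vectors built from $\tilde R_k=\hat\alpha_{1,k}^*\hat\alpha_{2,k}+\text{h.c.}$ Put
$$\tilde D_k=\tfrac12\kappa^{-2}\la\tilde R_k\Psi,(\HH-2E_N)\tilde R_k\Psi\ra\ge0 .$$
The double commutator in \eqref{dc}, formed with $\tilde a$, is a trigonometric polynomial in $k$. Its coefficients are expectations of local operators independent of $U$. By \eqref{proj}, uniformly in $k$,
$$\tilde D_k=\big(2d(2\tilde W-\tilde Q\gamma_k)+o(1)\big)\tilde g_k+\kappa^{-2}\tilde s\tilde h_k,\qquad\av\tilde D\le4\tilde W\tilde r^2+o(1).$$

Next, $\la\tilde R_k\Psi,R_p\Psi\ra=2\delta_{k,p}\la\hat\alpha_k\hat a_k^*\ra\la\hat\alpha_k^*\hat a_k\ra$. Both factors are real by reflection symmetry, and $[\alpha_x,a_x^*]=\kappa[\alpha_x,\alpha_x^*]$. Their product is therefore $\kappa^2f_k(f_k+\tilde s)$, where
$$f_k=\tilde g_k+\kappa^{-1}\la\hat\alpha_k^*(\hat a_k-\kappa\hat\alpha_k)\ra .$$
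Write $a_x-\kappa\alpha_x=u_x+u_x'$, with $u_x=a_x(1-\Pi_x)$ and $u_x'=\sqrt m\,|m-1\ra\la m|_x$ (zero if $m=0$). The operators $u_x'$ commute with all $\alpha_y^*$. By the Cauchy--Schwarz inequality and Parseval's identity,
$$\av|f-\tilde g|\le\|u_x\psi_N\|+\|(u_x')^*\psi_N\|=o(1),$$
and hence also $\av|f_+-\tilde g|=o(1)$. We repeat Step 2 of the proof of Proposition~\ref{prop:IR}, with $\varphi$ restricted to $\{f>0\}$. The powers of $\kappa$ cancel, and for $0\le\varphi\le1$ we get
$$\av\big(\varphi\,v\,f_+(f_++\tilde s)\big)\le\tfrac12\sqrt{\tilde W\av(\varphi^2\tilde D)}+o(1).$$

\textit{Step 4.} In Sections~\ref{sec:d3} and~\ref{sec:d2}, the left side of \eqref{IR} was used only through lower bounds which are affine in $g$, with bounded coefficients of $g$. In these bounds we may replace $f_+$ by $\tilde g$ at a cost $o(1)$. All other ingredients were verified in Steps 2 and 3. Thus $\liminf\tilde g_0/V\ge c_d\varrho(1-\varrho)$, and \eqref{gg} completes the proof.
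\end{proof}

\appendix

\section{Integrals over the Brillouin zone}\label{app:int}

The function $v$ is comparable to the distance from $\{0,\pi\}^d$, and lattice momenta with $v\ne0$ are at distance at least $\pi/L$ from that set. Hence $\av'f\to\int f$ whenever $f$ is continuous on $\{v\ne0\}$ and $|f|\le Cv^{-q}$ with $q<d$. This covers all Riemann sums used above.

\subsection{Three and more dimensions}

Let $\mathcal G=\int(1-\gamma)^{-1}=\sum_{j\ge0}\int\gamma^{2j}$. For $d=3$ this is Watson's integral $1.51638\ldots$ \cite{Wat}. For $d>3$, $\gamma$ is the average of its three-dimensional versions over triples of coordinates. By Jensen's inequality, $\mathcal G\le1.5164$ for all $d\ge3$.

We use two symmetries. First, $v_k^2=\frac12(1-\gamma_{2k})$. Second, $v$ is invariant under each shift $k_j\to k_j+\pi$. The average of $\gamma^2$ over these shifts is $(1-v^2)/d$, and that of $\gamma^4$ is at most $(3d-2)(1-v^2)^2/d^3$. Therefore
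$$I_0=\frac1{2d}\int\frac{1-v^2}v=\frac1{2\sqrt2\,d}\int\frac{1+\gamma}{\sqrt{1-\gamma}} .$$
The even Taylor coefficients of $(1+t)(1-t)^{-1/2}$ are $1,\frac78,\frac{75}{128},\dots$, and they decrease. Since $\int\gamma^2\le\frac16$, the last integral is at most
$$1+\tfrac{75}{128}(\mathcal G-1)+\tfrac{37}{128}\cdot\tfrac16\le1.3508 .$$
This gives $\sqrt{2d}\,I_0\le1.3508/(2\sqrt d)\le0.39$. By the Cauchy--Schwarz inequality,
$$2dI_1\le d\Big(\int\frac{\gamma^2}{v^2}\int\frac{\gamma^4}{v^2}\Big)^{1/2}\le\frac{\sqrt{3d-2}}d\sqrt{(2\mathcal G-1)(2\mathcal G-\tfrac32)}\le1.56 .$$
This proves \eqref{I01}.

\subsection{The square lattice}

Put $k=(x+y,x-y)$. Then $\gamma=\cos x\cos y$ and $v^2=\cos^2x+\cos^2y-2\gamma^2$. For functions of $\gamma$ and $v$, integration over $\{\gamma>0\}$ becomes $(2\pi^2)^{-1}dx\,dy$ on $(-\frac\pi2,\frac\pi2)^2$.

Let $z=(\tan x,\tan y)$. Then $v=\gamma|z|$ and $\gamma\,dx\,dy\le(1+|z|^2)^{-3/2}d^2z$. Polar coordinates give \eqref{It}.

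We turn to \eqref{three}. The first bound follows from $\int\gamma_+=2/\pi^2$ and $\int\gamma_+^2=\frac18$. For the third, the mean of $\cos^2x$ with weight $\sqrt{\cos x}$ is $\frac35$. Thus $\int\sqrt{\gamma_+}\,v^2=\frac{12}{25}\int\sqrt{\gamma_+}$, and
$$\int\sqrt{\gamma_+}\,v\le\frac{\sqrt{12}}5\int\sqrt{\gamma_+}=\frac{\sqrt{12}}5\cdot\frac{\Gamma(3/4)^2}{2\pi\,\Gamma(5/4)^2}<0.202 .$$
For the second, change variables to $\gamma$ and $t=\cos^2x+\cos^2y$. The image of the measure $v^{-1}dk/(2\pi)^2$ under $\gamma$ has on $(0,1)$ the density
$$\frac2{\pi^2}\int_{2\gamma}^{1+\gamma^2}\frac{dt}{\sqrt{(t-2\gamma)(1+\gamma^2-t)}\,\sqrt{(t+2\gamma)(t-2\gamma^2)}}
\le\frac{\big((1+\gamma)/2\big)^{-3/4}}{\pi\sqrt{2\gamma(1-\gamma)}} .$$
Here we used the Cauchy--Schwarz inequality for the arcsine law on an interval. For this law, the mean of $1/A$, with $A>0$ affine, is $(A_0A_1)^{-1/2}$, where $A_0,A_1$ are the endpoint values. Since $(1-u/2)^{-3/4}$ has positive Taylor coefficients, it is at most $1+\frac38u+\frac16u^2+\frac17u^3$ on $[0,1]$. Substituting $\gamma=1-\eta^2$, we conclude that
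$$\int\frac{\gamma_+^{3/2}p^2}v\le\frac{\sqrt2}\pi\int_0^1(1-\eta^2)(0.9-0.38\eta^2)^2\Big(1+\frac{3\eta^2}8+\frac{\eta^4}6+\frac{\eta^6}7\Big)d\eta=0.2211\ldots$$

\section{Two elementary inequalities}

Throughout, $\rho=(1-s)/2$, $w=(1-s^2)/4$ and $r=2\sqrt{w+W^2}$.

\begin{lemma}\label{lem:numB}
If $\frac12\le s<1$ and $\max(w,W_s)\le W\le\rho$, then the quantity $\Theta$ in \eqref{Theta} is at most $0.957$.
\end{lemma}

\begin{proof}
With $t=3s/(5r)$ we have $\Theta=\frac{20}{3s}(w/W+W)\,tI(t)$. By \eqref{It}, $tI(t)$ increases with $t$ and tends to $1/(3\pi)$. Since $W\le\rho\le\sqrt w$, it follows that $\Theta$ decreases with $W$. We may therefore set $W=\max(w,W_s)$. For $s\ge0.81$ this gives $\Theta\le20(1+w)/(9\pi s)<0.95$.

For this choice of $W$, the factor $r/W$ increases with $s$, and $I(t)$ decreases. Their values, rounded up, are
$$\begin{array}{c|cccccc}
s&0.50&0.54&0.60&0.67&0.74&0.81\\\hline
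I(t)&0.1923&0.1830&0.1688&0.1514&0.1327&\\
r/W&&4.962&5.225&5.658&6.275&7.109
\end{array}$$
On each interval, multiply the value of $I(t)$ at the left endpoint by that of $r/W$ at the right endpoint. All five products are below $0.957$.
\end{proof}

\begin{lemma}\label{lem:numA}
Let $W_s\le W\le\rho$ and $\Gamma_1\le\frac38$. The functions in \eqref{F} satisfy $F_1\ge0.0019$ for $0\le s\le0.35$, and $F_2\ge0.0019$ for $0.35\le s\le0.5$.
\end{lemma}

\begin{proof}
We first reduce to $W=W_s$. Decreasing $W$ towards $W_s$ preserves the hypotheses, and hence \eqref{ell}. We have
$$\partial_WF_i=0.5854-0.275s-2.2W-4.4W\Gamma_i+\ell\,\partial_W\Gamma_i+0.55s\,\partial_W\xi_i .$$
For $i=1$, we use $\partial_W\Gamma_1\ge7W$ and $\partial_W\xi_1\ge0$ to get $\partial_WF_1\ge0.4479-0.56W>0$. For $i=2$ and $s\ge0.35$ we have $W,\Gamma_2\le\rho\le0.325$, $\ell\ge0.498$, $\partial_W\Gamma_2\ge5.15W$ and $\partial_W\xi_2=-W$. Thus $\partial_WF_2\ge0.4479-1.35W>0$.

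Now set $W=W_s$. Expanding,
$$(0.5854-0.55\alpha_1)W+\zeta\ge-0.14333+0.0788s-0.0488s^2+0.0787s^3-0.0903s^4 .$$
For $s\le0.35$ we have
$$\ell\ge0.6009-0.275s+0.866s^2,\qquad\Gamma_1\ge0.253-0.125s-0.131s^2,\qquad\xi_1\ge0.025 .$$
For the second bound, write $W_s=0.2865(1-s^2)-0.0176$ in $\Gamma_1=W^2/w-W^2/2-\rho s/4$. For the third, note that $\xi_1$ decreases with $s$. Consequently
$$F_1\ge0.00869-0.0522s+0.1009s^2>0.0019 .$$
For $0.35\le s\le0.5$, using $W^2/\rho\ge\frac32W-\frac9{16}\rho$, we have
\begin{gather*}
\ell\ge0.6009-0.275s+0.843s^2,\qquad\Gamma_2\ge0.2109+0.0312s-0.238s^2,\\
\xi_2\ge0.0888-0.25s+0.191s^2 .
\end{gather*}
Consequently
$$F_2\ge-0.01661+0.0883s-0.1602s^2+0.275s^3-0.291s^4 .$$
This polynomial is concave, and it exceeds $0.002$ at $s=0.35$ and at $s=0.5$.
\end{proof}

\end{document}
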